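\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Bareket's inequality for arbitrary domains]{A sharp Bareket inequality for arbitrary domains via mass transport, and applications}
\author{Claude}
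\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the lowest eigenvalue of the Laplacian with an attractive Robin condition on an arbitrary bounded Lipschitz domain. In every dimension and for every coupling, we show that it does not exceed the eigenvalue of the ball which has the volume of the convex hull. Holes and dents need in fact only be counted with an explicit weight smaller than one. The ball is also optimal when any suitably normalized anisotropic perimeter is prescribed. The proof combines a trial function defined by a Monge--Amp\`ere equation with the centered logarithmic Brunn--Minkowski inequality.
\end{abstract}

\subjclass[2020]{Primary: 35P15; Secondary: 49Q10, 49Q22, 52A40}
\keywords{Robin Laplacian, Bareket's conjecture, convex hull, anisotropic perimeter, mass transport}

\maketitle

\section{Introduction}

\subsection{Motivation and context}

Throughout, $d\geq2$, $n=d-1$, and $\Omega\subset\R^d$ is a bounded connected open set with Lipschitz boundary and outer normal $\nu$. For $\alpha>0$ we study
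\[
\lambda(\Omega,\alpha)=\min_{v\in H^1(\Omega)\setminus\{0\}}
\frac{\int_\Omega|\nabla v|^2-\alpha\int_{\partial\Omega}v^2}{\int_\Omega v^2}\,.
\]
When $\Omega$ is smooth and $\alpha$ is large, the problem loses one dimension. The low eigenvalues are then governed by the effective operator $-\Delta_{\partial\Omega}-\alpha H$, where $H$ is the sum of the principal curvatures \cite{PP16}. Krej\v{c}i\v{r}\'{\i}k, Raymond, Royer and Siegl \cite[Sec.~3.3]{KRRS} obtained a reduction of this kind from a general norm-resolvent estimate. For the lowest eigenvalue one has \cite{PP15}
\begin{equation}\label{eq.asympt}
\lambda(\Omega,\alpha)=-\alpha^2-\alpha\max_{\partial\Omega}H+o(\alpha)\,,\qquad\alpha\to+\infty\,.
\end{equation}
The remainder depends on the domain. The question behind this paper is how the geometry controls $\lambda(\Omega,\alpha)$ at a \emph{fixed} coupling, uniformly over all domains.

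Bareket \cite{Bareket} conjectured in 1977 that the disk maximizes $\lambda(\cdot,\alpha)$ among planar domains of given area. Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK} showed that, in every dimension, spherical shells beat the ball of the same volume at large coupling. The ball is nevertheless known to be optimal in the following situations:
\begin{enumerate}[-]
\item at fixed volume, among domains close to the ball \cite{FNT15};
\item at fixed volume and weak coupling, in the plane \cite{FK} (see \cite{planar} for the sharp threshold), for convex domains \cite{GKP}, and for all domains \cite{nine};
\item at fixed perimeter and any coupling, in the plane \cite{AFK}, for convex domains \cite{BFNT}, and for all domains \cite{Zhao,nine}.
\end{enumerate}
Optimality at fixed volume and any coupling among convex domains was conjectured in \cite{AFK}; it is stated as an open problem in \cite{BFNT} and \cite{Kre}.

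We prove a sharp volume inequality which holds for all domains and all couplings. It bounds the possible failure of Bareket's conjecture in terms of the set $\conv\Omega\setminus\Omega$, where $\conv\Omega$ is the convex hull.

\subsection{The volume constraint}

Our first result requires no assumption on the shape or the topology of $\Omega$.

\begin{theorem}\label{th.hull}
Let $\alpha>0$ and let $B$ be a ball with $|B|=|\conv\Omega|$. Then
\[
\lambda(\Omega,\alpha)\leq\lambda(B,\alpha)\,,
\]
with equality if and only if $\Omega$ is a ball.
\end{theorem}

It follows from a more precise statement. Let $\mathrm d\theta$ be the uniform probability measure on $\Sph$, and set
\begin{equation}\label{eq.UE}
U(t)=\int_{\Sph}e^{t\theta_1}\dx\theta\,,\qquad E=UU''-(U')^2\,.
\end{equation}
The function $E$ is increasing on $[0,\infty)$ and $E(0)=1/d$. For $d=3$, one finds $E(t)=(\sinh^2t-t^2)/t^4$.

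\begin{theorem}\label{th.weight}
Let $\alpha>0$ and let $B$ be a ball of radius $r$ such that $\lambda(B,\alpha)\leq\lambda(\Omega,\alpha)$. Write $\lambda(B,\alpha)=-k^2$ with $k>0$, and set $\vartheta=\big(1-1/E(kr)\big)_+\in[0,1)$. Then
\[
|B|\leq|\Omega|+\vartheta\,|\conv\Omega\setminus\Omega|\,,
\]
with equality only if $\Omega$ is a translate of $B$.
\end{theorem}

\begin{remark}
Bareket's conjecture is the same statement with $\vartheta=0$. By \cite{FK}, some positive $\vartheta$ is needed at large coupling. It would not be enough to fill in the cavities of $\Omega$. Indeed, in $\R^3$ there are smooth domains diffeomorphic to a ball, with $H\leq1$ and arbitrarily small volume \cite{FNT16}. By \eqref{eq.asympt}, they beat the ball of the same volume for large $\alpha$. We do not decide whether $\vartheta=0$ is admissible for star-shaped domains, nor whether the maximizer among all domains of given volume is always a ball or a shell.
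\end{remark}

\subsection{Anisotropic perimeter constraints}

Let $K$ be a convex body with support function $h_K$. For a bounded Lipschitz open set $D$ we set
\[
\Per_K(D)=\int_{\partial D}h_K(\nu)\,.
\]
This quantity does not change when $K$ is translated. We write $\omega_d$ for the volume of the unit ball.

\begin{theorem}\label{th.aniso}
Let $\alpha>0$ and let $B$ be a ball such that $\lambda(B,\alpha)\leq\lambda(\Omega,\alpha)$. For every convex body $K$ with $|K|=\omega_d$ and every bounded Lipschitz open set $D\supset\Omega$,
\[
\Per_K(D)\geq|\partial B|\,.
\]
The inequality is strict unless $\Omega$ is a translate of $B$.
\end{theorem}

\begin{remark}
When $K$ is a ball, this is the fixed-perimeter theorem of \cite{Zhao,nine}, where enclosing sets $D$ already play a central role. For other $K$ it is the constraint that becomes anisotropic, while the operator remains the Euclidean Laplacian. In particular the perimeter of $\Omega$ may be replaced by that of any volume-preserving linear image of $\Omega$, see Section~\ref{sec.affine}.
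\end{remark}

\subsection{From mass transport to spectral estimates}

The trial functions of \cite{AFK,BFNT,GKP,Zhao,nine} depend on a distance to a boundary. Ours is a function of a convex potential $\f$, which solves a Monge--Amp\`ere equation of moment measure type \cite{BB,CK}. Its energy is estimated by the arithmetic-geometric mean inequality and the divergence theorem, as in the transport proofs of Sobolev and trace inequalities \cite{CNV,MV}.

The range of $\nabla\f$ is a convex body which we are free to choose. To control it we use one recent result. For a positive continuous function $b$ on $\Sph$, let
\[
W[b]=\{y\in\R^d:\ y\cdot\nu\leq b(\nu)\text{ for all }\nu\in\Sph\}\,.
\]

\begin{theorem}[Liu, Sun and Xiong {\cite[Theorem 1.1]{LSX}}]\label{th.logBM}
If $K_0$ and $K_1$ are convex bodies with centroid at the origin and $0<p<1$, then $|W[h_{K_0}^{1-p}h_{K_1}^p]|\geq|K_0|^{1-p}|K_1|^p$.
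\end{theorem}

This is the centered form of the logarithmic Brunn--Minkowski inequality. The origin-symmetric form was conjectured in \cite{BLYZ} and proved in \cite{OAI}. Both \cite{LSX} and \cite{OAI} are preprints. We apply Theorem~\ref{th.logBM} once, in Lemma~\ref{lem.target}, with $K_0$ the unit ball and $p=1/(d+2)$.

The passage from $\Omega$ to a larger set rests on the following elementary lemma, which we prove at once.

\begin{lemma}\label{lem.flux}
Let $Z:\R^d\to\R^d$ be locally Lipschitz, with $DZ$ symmetric and non-negative almost everywhere. Let $M$ be a convex body and $D\supset\Omega$ a bounded Lipschitz open set. Then
\[
\int_\Omega\dv Z\leq\Per_M(D)+\int_{\partial\Omega}\dist(Z,M)\,.
\]
\end{lemma}

\begin{proof}
The nearest-point projection $\Pi$ onto $M$ is $1$-Lipschitz, and it is the gradient of the convex function $\frac12(|z|^2-\dist(z,M)^2)$. Its mollification $\Pi_\delta$ at scale $\delta$ therefore has a symmetric non-negative Jacobian matrix, takes values in $M$, and satisfies $|\Pi_\delta-\Pi|\leq\delta$. The divergence of $\Pi_\delta(Z)$ is the trace of a product of two non-negative symmetric matrices, so it is non-negative. Hence
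\begin{align*}
\int_\Omega\dv Z&\leq\int_D\dv\Pi_\delta(Z)+\int_{\partial\Omega}\big(Z-\Pi_\delta(Z)\big)\cdot\nu\\
&\leq\int_{\partial D}h_M(\nu)+\int_{\partial\Omega}\big(\dist(Z,M)+\delta\big)\,.
\end{align*}
Now let $\delta\to0$.
\end{proof}

\subsection{Organization of the paper}

Section~\ref{sec.profiles} constructs the one-dimensional profiles and establishes the inequalities they satisfy. In Section~\ref{sec.proof} we define the trial function and prove Theorems~\ref{th.hull}, \ref{th.weight} and~\ref{th.aniso}. Section~\ref{sec.appl} contains applications to convex domains, to weak coupling and to affine images.

\section{One-dimensional profiles}\label{sec.profiles}

\subsection{The radial ground state}

The function $U(|x|)$ solves $\Delta v=v$, that is, $U''+nU'/t=U$. Symmetrizing \eqref{eq.UE} gives
\[
E(t)=\frac12\iint(\theta_1-\theta_1')^2e^{t(\theta_1+\theta_1')}\dx\theta\dx\theta'\,.
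\]
Thus $E$ is positive, even and strictly log-convex, and $E(0)=1/d$. The function $s=U'/U$ satisfies $s'=E/U^2$ and increases from $0$ to $1$ on $[0,\infty)$. For $t>0$ we set
\[
P=U^2-(U')^2\,,\qquad\kappa=\frac{s}{ts'}=\frac{UU'}{tE}\,,\qquad\gamma=\frac{1+s^2}{1-s^2}\,.
\]
The equation for $U$ gives $E=P-nUU'/t$ and $P'=2n(U')^2/t$. It follows that
\begin{equation}\label{eq.id1}
P=(1+n\kappa)E\,,\qquad tE'=n(\kappa-1)E\,,\qquad tP'=n(\gamma-1)P\,.
\end{equation}
In particular $(t^dE)'=t^nP$. Differentiating the first identity in \eqref{eq.id1} and the definition of $\gamma$, we get
\begin{equation}\label{eq.id2}
t\kappa'=(1+n\kappa)(\gamma-\kappa)\,,\qquad t\gamma'=\frac{\gamma^2-1}{\kappa}\,.
\end{equation}

\begin{lemma}\label{lem.bessel}
For $t>0$ the following properties hold.
\begin{enumerate}[\rm(i)]
\item $1<\kappa<\gamma$ and $\log(dE)\leq n(\kappa-1)$.
\item The ratio $\rho=(\gamma-1)/(\kappa-1)$ satisfies $1<\rho\leq1+2/d$.
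\item If $s^2\leq1/d$, or equivalently $n(\gamma-1)\leq2$, then $E<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By log-convexity, $n(\kappa-1)=t(\log E)'$ is positive, has a positive derivative, and dominates $\log E(t)-\log E(0)$. Then \eqref{eq.id2} gives $\kappa<\gamma$.

(ii) As $t\to0$ we have $\gamma-1\sim2t^2/d^2$ and $P=1+nt^2/d^2+O(t^4)$. Since $P=dE+tE'$, this yields $\kappa-1\sim2t^2/(d(d+2))$. Hence $\rho\to1+2/d$. Moreover, by \eqref{eq.id2},
\[
\frac{t\rho'}{\rho}=\frac{2+\rho(\kappa-1)}{\kappa}-(1+n\kappa)(\rho-1)\leq\max(2,\rho)-d(\rho-1)\,.
\]
The right-hand side is negative when $1+2/d<\rho<2$, and when $\rho>2$. For $d\geq3$ it is also negative at $\rho=2$. So $\rho'<0$ wherever $\rho>1+2/d$, and $\rho$ never exceeds this value.

(iii) As $E$ is increasing, it suffices to consider the point where $\gamma=1+2/n$. We have $\mathrm d\log P/\mathrm d\gamma=n\kappa/(\gamma+1)\leq n\gamma/(\gamma+1)$. Integrating from $\gamma=1$, we find $P\leq e^2(1+1/n)^{-n}$ at that point. If $d\geq3$, then
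\[
P\leq\frac{4e^2}{9}<4<d+\frac{2d}{d+2}\leq d+\frac2\rho=1+n\kappa\,,
\]
so $E<1$. If $d=2$, then $U$ is the Bessel function $I_0$. From $I_0(2.1)=2.4462\ldots$ and $I_1(2.1)=1.7454\ldots$ we get $s(2.1)^2>1/2$ and $E(2.1)<0.91$. We conclude by monotonicity.
\end{proof}

\subsection{A change of variables}

We fix $R>0$ and set $\sigma=s(R)$. Since $\kappa>1$, the map $t\mapsto\ell=\sigma t/s(t)$ is an increasing bijection from $(0,R]$ onto $(d\sigma,R]$. Note that $t\leq\ell$ and $\mathrm d\log\ell/\mathrm d\log t=1-1/\kappa$.

In the rest of this section, $\kappa$, $\gamma$, $\rho$ and $E$ are regarded as functions of $\ell$, and a dot denotes $\ell\,\mathrm d/\mathrm d\ell$. Their values at $R$ are unaffected, because $\ell=R$ when $t=R$. By \eqref{eq.id1} and \eqref{eq.id2},
\begin{equation}\label{eq.ode}
\dot\kappa=\frac{\kappa(1+n\kappa)(\gamma-\kappa)}{\kappa-1}\,,\qquad\dot E=n\kappa E\,.
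\end{equation}
For $\ell\geq R$ we leave the Bessel functions. We freeze $\gamma=\gamma(R)$ and \emph{define} $\kappa$ and $E$ by \eqref{eq.ode}. Then $\kappa$ increases and stays below $\gamma$. The bounds $1<\kappa<\gamma$ and $1<\rho\leq1+2/d$ therefore hold on all of $(d\sigma,\infty)$.

Next we set
\[
\Phi=(1+n\kappa)E\,,\qquad u=(\kappa\ell E/\sigma)^{1/2}\,,\qquad g=\ell(E-1)\,.
\]
For $\ell\leq R$ we have $\Phi=P(t)$ and $u=U(t)$. From \eqref{eq.ode},
\begin{equation}\label{eq.ode2}
\frac{\dot\Phi}{\Phi}=n\kappa\rho\,,\qquad\frac{2\dot u}{u}=(1+n\kappa)\rho\,,\qquad\frac{\mathrm dg}{\mathrm d\ell}=\Phi-1\,.
\end{equation}
Thus $\Phi$ and $u$ increase from $1$ to $+\infty$. The function $g$ is convex, and it increases from $g(d\sigma)=-n\sigma$ to $+\infty$.

Finally we introduce $\tau\in[0,\infty)$ by $\mathrm d\tau=(\ell/\sigma)\,\mathrm du/u$, with $\tau=0$ at $\ell=d\sigma$. For $\ell\leq R$ this is $\tau=t^2/2$. As functions of $\tau$, both $u$ and $\Phi$ are $C^1$ on $[0,\infty)$, and \eqref{eq.ode2} gives
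\begin{equation}\label{eq.tau}
u_\tau=\frac{\sigma u}{\ell}\,,\qquad\Phi_\tau=\frac{2n\sigma^2u^2}{\ell^2}\,.
\end{equation}
We set $u=\Phi=1$ for $\tau<0$. The convex function $g$ lies above its tangents, and $g-\ell(\Phi-1)=-n\sigma u^2$. Therefore
\begin{equation}\label{eq.young}
b\,\big(\Phi(\tau)-1\big)\leq g(b)+n\sigma u(\tau)^2\qquad\text{for all }b\geq d\sigma,\ \tau\in\R\,.
\end{equation}

\subsection{Two inequalities for the profiles}

We define a strictly increasing $C^1$ weight on $[0,\infty)$ by
\[
m(r)=P(r)\quad(r\leq R)\,,\qquad m(r)=P(R)\,(r/R)^{n(\gamma(R)-1)}\quad(r\geq R)\,.
\]
The first inequality will be used inside $\Omega$.

\begin{lemma}\label{lem.tangent}
For all $\ell>d\sigma$ and $r\geq0$,
\[
u^2\Big(1-\frac{\sigma^2r^2}{\ell^2}\Big)\leq\Phi^{d/n}\,m(r)^{-1/n}\,.
\]
\end{lemma}

\begin{proof}
Let $A(z)=m(\sqrt z)^{-1/n}$. For $z=t^2<R^2$ we have $-A'(z)=A(z)(\gamma-1)/(2t^2)$, with $\gamma$ and $\kappa$ evaluated at $t$. By \eqref{eq.id1} and \eqref{eq.id2},
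\[
t\frac{\mathrm d}{\mathrm dt}\log\big(-A'(t^2)\big)=-(\gamma-1)+\frac{\gamma+1}{\kappa}-2=-(\gamma+1)\Big(1-\frac1\kappa\Big)<0\,.
\]
For $z>R^2$, $A$ is a multiple of a negative power of $z$. Being $C^1$, it is convex on $[0,\infty)$.

Let $r_\ell=t$ if $\ell\leq R$, and $r_\ell=\ell$ if $\ell\geq R$. The number $\varsigma=\sigma r_\ell/\ell$ equals $s(t)$ or $\sigma$ respectively, so $\gamma-1=2\varsigma^2/(1-\varsigma^2)$. It is enough to show that the affine function
\[
z\longmapsto\Phi^{-d/n}u^2\big(1-\sigma^2z/\ell^2\big)
\]
is tangent to $A$ at $z=r_\ell^2$. At this point, $z\,\mathrm d/\mathrm dz$ of the logarithm equals $-(\gamma-1)/2$ for both functions. It remains to check that $\Phi^{-d/n}u^2(1-\varsigma^2)=m(r_\ell)^{-1/n}$. For $\ell\leq R$, both sides equal $P(t)^{-1/n}$. For $\ell\geq R$, the dot derivative of the logarithm of the left-hand side is $-d\kappa\rho+(1+n\kappa)\rho=-(\gamma-1)$, which is also that of the right-hand side.
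\end{proof}

The second inequality will be used to choose the range of the transport map. Let
\[
\Psi(r)=\int_0^r\big(m(r')-1\big)(r')^n\dx r'\,.
\]
When $E(R)>1$, the function $g$ has a unique zero $\ell_0$, and $\ell_0<R$. We then set $h=g/g(R)$ on $(\ell_0,\infty)$.

\begin{lemma}\label{lem.power}
Assume that $E(R)>1$. On $(\ell_0,\infty)$, the function $h(\ell)^{1/(d+2)}/\ell$ is non-decreasing, and
\[
\Psi(\ell)-\Psi(R)\geq c\,\big(h(\ell)^{d/(d+2)}-1\big)\,,\qquad c=\frac{d+2}{d}R^ng(R)>0\,.
\]
\end{lemma}

\begin{proof}
Let $q=\dot h/h=(\Phi-1)/(E-1)$. The first assertion means that $q\geq d+2$. With $y=n(\kappa-1)$, this amounts to the non-negativity of
\[
F=\Phi-1-(d+2)(E-1)=d+1-(2-y)E\,.
\]
For $\ell\leq R$, Lemma~\ref{lem.bessel}(i) gives $(2-y)E\leq(2-y)_+e^y/d\leq e/d$, so $F>0$. For $\ell\geq R$,
\[
\dot F=n\kappa E\big((1+n\kappa)\rho-d-2\big)=n\kappa E\big(d\rho+n(\gamma(R)-1)-d-2\big)\,.
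\]
This is positive, because $\rho>1$, and $n(\gamma(R)-1)>2$ by Lemma~\ref{lem.bessel}(iii). Hence $q\geq d+2$.

The derivative of $\Psi-c\,h^{d/(d+2)}$ with respect to $\ell$ has the sign of $N-1$, where
\[
N=\Big(\frac\ell R\Big)^n\,\frac{m(\ell)-1}{\Phi-1}\,h^{2/(d+2)}\,.
\]
Since $N(R)=1$, it suffices to prove that $N$ is non-decreasing. We have
\[
\frac{\ell m'(\ell)}{m(\ell)-1}\geq\frac{\ell m'(\ell)}{m(\ell)}\geq n(\gamma-1)=n(\kappa-1)\rho\,.
\]
The second inequality is an equality for $\ell\geq R$. For $\ell\leq R$ it follows from \eqref{eq.id1}, since $t\leq\ell$ and $s$ is increasing. We also have
\[
\frac{n\kappa}{\Phi-1}=1-\frac{1+n\kappa}{q}\leq1-\frac dq\,.
\]
Using \eqref{eq.ode2} and then $d\rho\leq d+2$, we deduce
\begin{align*}
\frac{\dot N}{N}&\geq n+n(\kappa-1)\rho-n\kappa\rho\Big(1+\frac1{\Phi-1}\Big)+\frac{2q}{d+2}\\
&\geq n-d\rho\Big(1-\frac1q\Big)+\frac{2q}{d+2}\geq\frac{d+2}{q}+\frac{2q}{d+2}-3\,.
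\end{align*}
With $z=q/(d+2)\geq1$, the last expression equals $(2z-1)(z-1)/z$, which is non-negative.
\end{proof}

\section{The trial function and the main theorems}\label{sec.proof}

Suppose that $B$ has radius $r$ and that $-k^2=\lambda(B,\alpha)\leq\lambda(\Omega,\alpha)$. We dilate all sets by the factor $k$. Then $B$ has radius $R=kr$ and ground state $U(|x|)$, and the coupling becomes $\sigma=s(R)$. The hypothesis now reads
\begin{equation}\label{eq.hyp}
Q(v)=\int_\Omega\big(|\nabla v|^2+v^2\big)-\sigma\int_{\partial\Omega}v^2\geq0\qquad\text{for all }v\in H^1(\Omega)\,.
\end{equation}
All three theorems will follow from the next proposition. Recall that $g(R)=R(E(R)-1)$.

\begin{proposition}\label{prop.main}
Assume \eqref{eq.hyp}.
\begin{enumerate}[\rm(i)]
\item If $E(R)\leq1$, then $|\Omega|\geq|B|$.
\item If $E(R)>1$, then for $K$ and $D$ as in Theorem~\ref{th.aniso},
\[
g(R)\big(\Per_K(D)-|\partial B|\big)+n\big(|\Omega|-|B|\big)\geq0\,.
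\]
\end{enumerate}
In both cases, equality implies that $\Omega$ contains a translate of $B$.
\end{proposition}

From now on, $u$ and $\Phi$ are functions of $\tau\in\R$.

\subsection{Definition of the trial function}

Let $L$ be a convex body containing the origin in its interior. We set $\mu(y)=m(|y|)^{d/n}$. We also set $\Gamma(\tau)=\Phi(\tau)^{d/n}$ for $\tau>0$ and $\Gamma(\tau)=0$ for $\tau\leq0$.

\begin{lemma}\label{lem.transport}
There is a convex function $\f:\R^d\to\R$, with $\nabla\f\in L$ almost everywhere, such that $\nabla\f$ pushes the measure $\Gamma(\f)\dx x$ on $\Omega$ forward to the measure $\mu\dx y$ on $L$.
\end{lemma}

\begin{proof}
We adapt the variational argument of \cite{Gangbo}. The function $G(\tau)=\int_0^\tau\Gamma$ is non-negative, non-decreasing, and superlinear at $+\infty$. For $w\in C(L)$ let
\[
w^*(x)=\max_{y\in L}\big(x\cdot y-w(y)\big)\,,\qquad J(w)=\int_\Omega G(w^*)\dx x+\int_Lw\,\mu\dx y\,.
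\]
Replacing $w$ by $\max_{x\in\overline\Omega}(x\cdot y-w^*(x))$ does not increase $w$ and does not change $w^*$ on $\overline\Omega$. So we may minimize $J$ over functions with a fixed Lipschitz constant. For these, $w-w(0)$ and $w^*+w(0)$ are uniformly bounded on $L$ and $\Omega$ respectively. Hence $J(w)\to+\infty$ as $|w(0)|\to\infty$. By the Arzel\`a--Ascoli theorem, $J$ has a minimizer $w$ in $C(L)$. We set $\f=w^*$.

Let $\eta\in C(L)$. Where $\f$ is differentiable, the maximum defining $\f(x)$ is attained only at $y=\nabla\f(x)$. At such points the derivative of $(w+\eps\eta)^*(x)$ at $\eps=0$ is $-\eta(\nabla\f(x))$. The difference quotients are uniformly bounded, and $G$ is locally Lipschitz and $C^1$ away from $0$. If $\{\f=0\}$ is a null set, dominated convergence gives
\begin{equation}\label{eq.EL}
\int_\Omega\Gamma(\f)\,\eta(\nabla\f)\dx x=\int_L\eta\,\mu\dx y\,.
\end{equation}

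If $\{\f=0\}$ has positive measure, then $\min\f=0$ by convexity, and $\nabla\f=0$ almost everywhere on this set. The same argument then proves \eqref{eq.EL} for all $\eta$ with $\eta(0)=0$. Neither measure charges the origin, since $\nabla\f(x)=0$ implies $\Gamma(\f(x))=0$. So \eqref{eq.EL} holds for all $\eta$.
\end{proof}

Our trial function is the Lipschitz function
\[
v=u(\f)\,.
\]
Let $\Omega_+=\Omega\cap\{\f>0\}$. Below, $D^2\f$ is the Alexandrov Hessian, that is, the density of the absolutely continuous part of the distributional Hessian, and $\Delta\f$ is its trace. If the gradient of a convex function pushes one density forward to another, the Jacobian equation holds almost everywhere for the first density, with this Hessian \cite[Theorem 4.4 and Remark 4.5]{McCann}. Here it reads
\begin{equation}\label{eq.MA}
\det D^2\f=j^d\,,\qquad j=\Big(\frac{\Phi(\f)}{m(|\nabla\f|)}\Big)^{1/n}\,,\qquad\text{a.e. in }\Omega_+\,.
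\end{equation}

\subsection{Comparison of the energies}

We introduce the quantity
\[
\mathcal I=\int_{\Omega_+}\Big((\Phi(\f)-1)\Delta\f+\Phi_\tau(\f)|\nabla\f|^2\Big)\dx x\,.
\]
To bound it from above, let $\f_\eps$ be a mollification of $\f$ and let $Z_\eps=(\Phi(\f_\eps)-1)\nabla\f_\eps$. This field is locally Lipschitz, and $\nabla\f_\eps\in L$. Its Jacobian matrix
\[
(\Phi(\f_\eps)-1)D^2\f_\eps+\Phi_\tau(\f_\eps)\nabla\f_\eps\otimes\nabla\f_\eps
\]
is symmetric and non-negative almost everywhere. On $\Omega_+$, its trace converges almost everywhere to the integrand of $\mathcal I$. Fatou's lemma gives
\begin{equation}\label{eq.fatou}
\mathcal I\leq\liminf_{\eps\to0}\int_\Omega\dv Z_\eps\,.
\end{equation}
The lower bound is where the Robin problem enters.

\begin{lemma}\label{lem.energy}
Under \eqref{eq.hyp},
\[
\mathcal I-n\sigma\int_{\partial\Omega}v^2+n|\Omega|\geq\int_L\big(m(|y|)-1\big)\dx y\,.
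\]
Equality implies that $\Omega$ contains a translate of $B$.
\end{lemma}

\begin{proof}
We work at a point of $\Omega_+$ where \eqref{eq.MA} holds, and write $\Phi=\Phi(\f)$ and $m=m(|\nabla\f|)$. Let $\ell$ be the value corresponding to $\tau=\f$. By \eqref{eq.tau} and Lemma~\ref{lem.tangent},
\[
\Phi_\tau|\nabla\f|^2-n\big(|\nabla v|^2+v^2\big)=-nu^2\Big(1-\frac{\sigma^2|\nabla\f|^2}{\ell^2}\Big)\geq-n\Phi j\,.
\]
The arithmetic-geometric mean inequality gives $\Delta\f\geq dj$. Moreover $dj-n\leq j^d$ and $\Phi j=mj^d$. Consequently
\begin{equation}\label{eq.pointwise}
\begin{aligned}
(\Phi-1)\Delta\f+\Phi_\tau|\nabla\f|^2-n\big(|\nabla v|^2+v^2\big)+n
&\geq\Phi j-(dj-n)\\
&\geq(m-1)\det D^2\f\,.
\end{aligned}
\end{equation}
We integrate over $\Omega_+$. By \eqref{eq.MA} and Lemma~\ref{lem.transport}, the right-hand side gives $\int_L(m(|y|)-1)\dx y$. Almost everywhere in $\Omega\setminus\Omega_+$ we have $|\nabla v|^2+v^2=1$. Hence
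\[
\mathcal I-n\sigma\int_{\partial\Omega}v^2+n|\Omega|\geq\int_L\big(m(|y|)-1\big)\dx y+nQ(v)\,,
\]
and $Q(v)\geq0$.

Suppose now that equality holds. Then $Q(v)=0$, so $v$ minimizes $Q$. Thus $\Delta v=v$ in $\Omega$ and $\partial_\nu v=\sigma v$ on $\partial\Omega$ in the weak sense, and $v$ is analytic in $\Omega$. Equality in \eqref{eq.pointwise}, together with $\Phi>1$, gives $j=1$ and $D^2\f=\mathrm{Id}$ almost everywhere in $\Omega_+$. In particular $\Phi(\f)=m(|\nabla\f|)$ there.

By Lemma~\ref{lem.transport}, $|\nabla\f|<R$ on a subset of $\Omega_+$ of positive measure. So the open set $\Omega\cap\{0<\f<R^2/2\}$ is not empty. On this set $v=U(\sqrt{2\f})$, so $\f$ is smooth, with $D^2\f=\mathrm{Id}$ and $|\nabla\f|^2=2\f$. Hence there is a point $a$ such that $\f=|x-a|^2/2$ on some open subset of $\Omega\cap B(a,R)$. By analyticity, $v=U(|x-a|)$ on $\Omega$.

The boundary condition now forces $s(|x-a|)\geq\sigma$, that is $|x-a|\geq R$, almost everywhere on $\partial\Omega$. By continuity this holds everywhere on $\partial\Omega$. The ball $B(a,R)$ meets $\Omega$ but not $\partial\Omega$, so it is contained in $\Omega$.
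\end{proof}

Since $(t^dE)'=t^nP$, the right-hand side in Lemma~\ref{lem.energy} is explicit for the ball of radius $R$:
\begin{equation}\label{eq.ball}
\int_{|y|\leq R}\big(m(|y|)-1\big)\dx y=d\omega_d\,\Psi(R)=g(R)|\partial B|+n|B|\,.
\end{equation}

\subsection{Choice of the target}

\begin{lemma}\label{lem.target}
Assume that $E(R)>1$. Let $K$ be a convex body with centroid at the origin and $|K|=\omega_d$. Define $b:\Sph\to(\ell_0,\infty)$ by $g(b(\nu))=g(R)h_K(\nu)$, and let $L=W[b]$. Then
\[
\int_L\big(m(|y|)-1\big)\dx y\geq g(R)|\partial B|+n|B|\,.
\]
\end{lemma}

\begin{proof}
Let $p=1/(d+2)$ and $L_0=W[h_K^p]$. By Theorem~\ref{th.logBM}, $|L_0|\geq\omega_d$. Denote by $r(\theta)$ and $r_0(\theta)$ the radial functions of $L$ and $L_0$.

Fix $\theta\in\Sph$. Since $r(\theta)\theta\in\partial L$, there is $\nu$ such that $r(\theta)\,\theta\cdot\nu=b(\nu)$. In particular $r(\theta)\geq b(\nu)>\ell_0$. We have $h(b(\nu))=h_K(\nu)$, so the first part of Lemma~\ref{lem.power} gives
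\[
r_0(\theta)\leq\frac{h_K(\nu)^p}{\theta\cdot\nu}=\frac{h(b(\nu))^p}{b(\nu)}\,r(\theta)\leq h(r(\theta))^p\,.
\]
By the second part, $\Psi(r(\theta))-\Psi(R)\geq c\,(r_0(\theta)^d-1)$. The average of the right-hand side over $\Sph$ is $c\,(|L_0|/\omega_d-1)\geq0$. We conclude with polar coordinates and \eqref{eq.ball}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.main}]
(i) We take $L=\{|y|\leq R\}$. By \eqref{eq.young}, $Z_\eps\cdot\nu\leq g(R)+n\sigma u(\f_\eps)^2$ on $\partial\Omega$. The divergence theorem and \eqref{eq.fatou} give
\[
\mathcal I\leq g(R)|\partial\Omega|+n\sigma\int_{\partial\Omega}v^2\,.
\]
With Lemma~\ref{lem.energy} and \eqref{eq.ball}, we obtain
\begin{equation}\label{eq.weak}
g(R)\big(|\partial\Omega|-|\partial B|\big)+n\big(|\Omega|-|B|\big)\geq0\,.
\end{equation}
Suppose that $\xi=|\Omega|/|B|\leq1$. By the isoperimetric inequality, $|\partial\Omega|\geq\xi^{n/d}|\partial B|\geq\xi|\partial B|$. Since $g(R)\leq0$, the left-hand side of \eqref{eq.weak} is at most
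\[
\big(g(R)|\partial B|+n|B|\big)(\xi-1)=\big(dE(R)-1\big)|B|\,(\xi-1)\,.
\]
As $dE(R)>1$, we must have $\xi=1$. Equality then holds in \eqref{eq.weak}, and hence in Lemma~\ref{lem.energy}.

(ii) We translate $K$ so that its centroid is the origin, and take $L$ as in Lemma~\ref{lem.target}. Let $M=g(R)K$. By \eqref{eq.young}, at every point and for every $\nu\in\Sph$,
\[
Z_\eps\cdot\nu\leq\big(\Phi(\f_\eps)-1\big)b(\nu)\leq h_M(\nu)+n\sigma u(\f_\eps)^2\,.
\]
This means that $\dist(Z_\eps,M)\leq n\sigma u(\f_\eps)^2$. Lemma~\ref{lem.flux} and \eqref{eq.fatou} give
\[
\mathcal I\leq g(R)\Per_K(D)+n\sigma\int_{\partial\Omega}v^2\,.
\]
The inequality follows from Lemmas~\ref{lem.energy} and~\ref{lem.target}. If it is an equality, so is the inequality of Lemma~\ref{lem.energy}.
\end{proof}

\subsection{Proof of Theorems~\ref{th.hull}, \ref{th.weight} and~\ref{th.aniso}}

We use the Wulff inequality: if $|K|=\omega_d$, then
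\begin{equation}\label{eq.wulff}
\Per_K(D)\geq d\,\omega_d^{1/d}|D|^{n/d}=|\partial B|\big(|D|/|B|\big)^{n/d}\,,
\end{equation}
with equality when $\overline D$ is homothetic to $K$. Note also that an open set which contains a translate of $B$ and has volume at most $|B|$ is equal to that translate.

\begin{proof}[Proof of Theorem~\ref{th.aniso}]
Suppose that $\Per_K(D)\leq|\partial B|$. By \eqref{eq.wulff}, $|\Omega|\leq|D|\leq|B|$. Whichever case of Proposition~\ref{prop.main} applies, it must hold with equality. Hence $\Omega$ is a translate of $B$, and then \eqref{eq.wulff} gives $\Per_K(D)=|\partial B|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.weight}]
If $E(R)\leq1$, then $\vartheta=0$ and we apply Proposition~\ref{prop.main}(i). Otherwise, let $D=\conv\Omega$ and let $K$ be homothetic to $\overline D$, with $|K|=\omega_d$. By concavity of $\xi\mapsto\xi^{n/d}$,
\[
\Per_K(D)-|\partial B|=|\partial B|\Big(\big(|D|/|B|\big)^{n/d}-1\Big)\leq\frac nR\big(|D|-|B|\big)\,.
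\]
Proposition~\ref{prop.main}(ii) then gives $(E(R)-1)(|D|-|B|)+|\Omega|-|B|\geq0$. Dividing by $E(R)$ yields the stated inequality. In case of equality, $|\Omega|\leq|B|$ and equality holds in Proposition~\ref{prop.main}, so $\Omega$ is a translate of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.hull}]
Suppose that $\lambda(\Omega,\alpha)\geq\lambda(B,\alpha)$. By Theorem~\ref{th.weight},
\[
|B|\leq|\Omega|+\vartheta|\conv\Omega\setminus\Omega|\leq|\conv\Omega|=|B|\,.
\]
Thus equality holds, and $\Omega$ is a translate of $B$.
\end{proof}

\section{Examples of applications}\label{sec.appl}

We return to the original scale. For a ball $B$ of radius $r$ with $\lambda(B,\alpha)=-k^2$, we keep the notation $R=kr$, so that $s(R)=\alpha/k$.

\subsection{Convex domains and the large coupling expansion}

For convex $\Omega$, Theorem~\ref{th.hull} is the inequality conjectured in \cite{AFK}: the ball is the unique maximizer at fixed volume, for every $\alpha>0$. For general domains, we obtain a counterpart of \eqref{eq.asympt} without remainder.

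\begin{proposition}
Let $r$ be defined by $\omega_dr^d=|\conv\Omega|$. For all $\alpha>0$,
\[
\lambda(\Omega,\alpha)<-\alpha^2-\frac{(d-1)\alpha}{r}\,.
\]
\end{proposition}

\begin{proof}
We have $0<s'(R)=1-s(R)^2-ns(R)/R$. Multiplying by $k^2$ gives $k^2>\alpha^2+n\alpha/r$. We conclude with Theorem~\ref{th.hull}.
\end{proof}

By \eqref{eq.asympt} for the ball, neither coefficient can be improved.

\subsection{Weak coupling}

When $\vartheta=0$, Theorem~\ref{th.weight} gives Bareket's original inequality. In \cite[Corollary B]{nine} this inequality was obtained, in a quantitative form, for $\alpha r\leq1/10$.

\begin{proposition}
Let $B$ be a ball of radius $r$ with $|B|=|\Omega|$, and assume that $\alpha r\leq\max(1,\frac12\log d)$. Then $\lambda(\Omega,\alpha)\leq\lambda(B,\alpha)$, with equality only if $\Omega$ is a ball.
\end{proposition}

\begin{proof}
It suffices to show that $E(R)\leq1$. We have $\alpha r=Rs(R)$. Since $t/s(t)$ increases from $d$, we also have $s'(R)\leq s(R)/R\leq1/d$. If $\alpha r\leq1$, then $s(R)^2\leq1/d$ and Lemma~\ref{lem.bessel}(iii) applies. In any case, $E(R)=s'(R)U(R)^2\leq e^{2Rs(R)}/d$, which covers $\alpha r\leq\frac12\log d$.
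\end{proof}

\subsection{Affine images and surface area measures}\label{sec.affine}

The image under $\nu$ of the surface measure of $\partial\Omega$ has barycenter zero and is not concentrated on a great subsphere. By Minkowski's existence theorem \cite[Sec.~8.2]{Schneider}, it is the surface area measure of a convex body $\Omega^\flat$. For a polyhedron, $\Omega^\flat$ depends only on the areas and the normals of the faces.

\begin{proposition}
Let $B$ be a ball. Assume either that $|\partial B|=|\partial(A\Omega)|$ for some matrix $A$ with $\det A=1$, or that $|B|=|\Omega^\flat|$. Then $\lambda(\Omega,\alpha)\leq\lambda(B,\alpha)$ for all $\alpha>0$, with equality only if $\Omega$ is a ball.
\end{proposition}

\begin{proof}
In the first case, let $K$ be the image of the closed unit ball under $A^{-1}$. Then $\Per_K(\Omega)=|\partial(A\Omega)|=|\partial B|$. In the second case, let $K$ be homothetic to $\Omega^\flat$ with $|K|=\omega_d$. Then $\Per_K(\Omega)=\Per_K(\Omega^\flat)=|\partial B|$. In both cases, Theorem~\ref{th.aniso} with $D=\Omega$ shows that $\lambda(\Omega,\alpha)\geq\lambda(B,\alpha)$ is possible only if $\Omega$ is a translate of $B$.
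\end{proof}

\end{document}
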